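\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate,fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\act}{\triangleright}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{definition}
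\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\title{Lattices in complex quantum groups and hyperfinite subfactors of all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be any compact simple Lie group, and suppose that $q^{-2}$ is a sufficiently large prime power. We prove that the representation category of $K_q$ is a full category of bimodules over the hyperfinite II$_1$ factor. Hence $K_q$ acts minimally on an injective factor, and every Lie type of rank at least two yields hyperfinite subfactors whose standard invariants have property (T) and the Howe-Moore property. The main step is the construction of a module category of finite covolume, which is the analogue of a lattice in the Drinfel'd double of $K_q$. The proof is uniform in the root system. It uses a finite building, of twisted type if $K$ is not simply laced, and an Euler product of Soibelman representations indexed by the cuspidal representations of finite general linear groups.
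\end{abstract}

\maketitle

\section{Introduction}
The Howe-Moore property and property (T) of a simple Lie group are useful because the group has lattices and interesting measure preserving actions. Both properties have quantum versions. Let $K$ be a connected compact simple Lie group and $0<q<1$. Arano, de Laat and Wahl \cite{adw} proved that $\Rep(K_q)$ has the Howe-Moore property if $K$ has trivial center, and Arano \cite{arano} proved that it has property (T) if $K$ has rank at least two. It is proposed in \cite{adw} to apply such results to actions of tensor categories on von Neumann algebras.

Very few actions are available, however. Every standard invariant is realized on $L(\F_\infty)$ \cite{ps}, so the natural question is what can be realized on the hyperfinite II$_1$ factor $R$. Infinite tensor products do not help here, because a quantum flag manifold appears in the relative commutant \cite{izumi,tomatsu}. This is the difficulty behind Ueda's question \cite{ueda} of which compact quantum groups of non-Kac type act minimally on injective factors (see also \cite{vaes}).

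For $K=\mathrm{SU}(2)$, the question is closely tied to Jones's problem on the indices of irreducible subfactors of $R$. Hyperfinite subfactors with Temperley-Lieb-Jones standard invariant were found by Ocneanu, Schou \cite{schou} and Bisch \cite{bisch}, and there has been much recent progress \cite{bc,kitamura,ww,bn}. We know of no corresponding construction for general root systems, not even for the property (T) standard invariants of Popa and Vaes \cite{pv}. The following theorem treats all of them. Short roots are normalized by $(\al,\al)=2$.

\begin{thmA}
Let $K$ be a connected simply connected compact simple Lie group with $N$ positive roots. Let $r>6N^2$ be a prime power, and let $q=r^{-1/2}$. Then there is a fully faithful unitary tensor functor from $\Rep(K_q)$ to the category of finite index bimodules over $R$.
\end{thmA}

\begin{corB}
For $K$ and $q$ as in Theorem A, the quantum group $K_q$ acts minimally on an injective factor. Moreover, $R$ has an irreducible subfactor whose category of bimodules is $\Rep((K/Z(K))_q)$. This category has the Howe-Moore property, and it has property (T) if $K$ has rank at least two.
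\end{corB}

Theorem A comes from an existence theorem for lattices. We say that a connected semisimple module $C^*$-category $\cM$ over $\Rep(K_q)$ has \emph{finite covolume} if there is a positive additive function $\Dim$ on its objects such that
\[
 \Dim(V\ot m)=\dim_q(V)\Dim(m) \qquad\text{and}\qquad \sum_{m\in\Irr(\cM)}\Dim(m)^2<\infty .
\]
If the Drinfel'd double of $K_q$ is viewed as a complex group $G$, then $\Irr(\cM)$ plays the role of $K\backslash G/\Gamma$ for a lattice $\Gamma$. The case of one simple object is that of a dimension preserving fiber functor, whose existence in higher rank was asked about by Vaes and Valvekens \cite{vv}. Jaeger's Higman-Sims model is a sporadic example of finite covolume in type $B_2$ \cite{kuperberg}. Module categories in positive characteristic were obtained from buildings of type $\tilde A_n$ in \cite{cjones,mcgovern}.

\begin{thmC}
For $K$ and $q$ as in Theorem A, the category $\Rep(K_q)$ has a module category $\cM$ of finite covolume. It has a simple object $o$ such that, for every $V$, the dimension of $\Mor(o,V\ot o)$ is the constant term of
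\[
 \operatorname{ch}(V)\prod_{\al>0}\frac{1-e^{-\al}}{1-q^{-(\al,\al)}e^{-\al}} .
\]
\end{thmC}

Let us describe the proof. In rank one, the fusion graph of $\cM$ is a star with one infinite ray for each point of $\mathbb P^1(\F_r)$. The morphisms that connect two rays are counted by
\begin{equation}\label{eq:euler}
 \frac{1-z}{1-rz}=\prod_v\frac{1}{1-z^{|v|}},
\end{equation}
where $v$ runs over the cuspidal representations of the groups $\GL_{|v|}(\F_r)$. We show that every $v$ gives an action of a quantum $\mathrm U(2)$, that these actions commute, and that \eqref{eq:euler} is the character of a tensor product of Soibelman modules.

For general $K$, we put such a star on every panel of a finite building. The Hasse-Davenport relation allows us to combine the rank one actions into an action of one large quantum group. The modules attached to pairs of opposite chambers are then irreducible, and this forces the relations between different panels. No presentation of $\Rep(K_q)$ is used, so the exceptional types need no separate treatment. The passage from opposite chambers to the whole building is modelled on Weil's group chunk theorem \cite{weil}. A second factor of the large quantum group provides the commuting squares for Theorem A.

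The bound on $r$ comes from a general position argument, and we have not optimized it. We do not decide what happens for other values of $q$.

Section \ref{sec:prelim} contains preliminaries. The rank one case is treated in Section \ref{sec:rankone}, and the rank one algebras are put over a common base in Section \ref{sec:base}. We prove Theorem C in Section \ref{sec:lattice}, and Theorem A and Corollary B in Section \ref{sec:hyperfinite}.

\section{Preliminaries}\label{sec:prelim}
We fix $K$, $N$, $r$ and $q$ as in Theorem A. We write $\al_i$ and $\omega_i$, with $i\in I$, for the simple roots and fundamental weights, $P$ for the weight lattice, $\rho$ for the half sum of the positive roots, $W$ for the Weyl group and $w_0$ for its longest element. We put $d_i=(\al_i,\al_i)/2$, $a_{ij}=(\al_i,\al_j)/d_i$, $r_i=r^{d_i}$ and $k_i=\F_{r_i}$, and we define $i^*$ by $s_iw_0=w_0s_{i^*}$.

\subsection{Soibelman modules}
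Let $\G$ be the $q$-deformation of a compact connected group, with character lattice $X$ of its maximal torus, simple roots $\al_a$ and coordinate algebra $\cO$ (see \cite{nt}). Matrix coefficients $u_{kl}$ are taken in orthonormal bases of weight vectors, and $u_{kl}$ has bidegree $(\mathrm{wt}\,k,\mathrm{wt}\,l)$. For $\mathrm U_t(2)$, the determinant representation is spanned by $b_1\ot b_2-t\,b_2\ot b_1$, where $b_1$ is the highest weight vector of $\C^2$.

The coordinate algebra of $\mathrm{SU}_t(2)$ acts on the span of vectors $e_0,e_1,\dots$ by
\[
 u_{11}e_n=\sqrt{1-t^{2n}}\,e_{n-1},\quad u_{22}e_n=\sqrt{1-t^{2n+2}}\,e_{n+1},\quad u_{21}e_n=t^ne_n,\quad u_{12}e_n=-t^{n+1}e_n .
\]
This gives a representation $\pi_a$ of $\cO$ for every simple root. For a reduced word $\mathbf a=(a_1,\dots,a_m)$ of an element $w$ of the Weyl group, put
\[
 \Pi_{\mathbf a}=\pi_{a_1}\ot\dots\ot\pi_{a_m}\ot\C[X],\qquad \Omega_\nu=e_0\ot\dots\ot e_0\ot\nu,
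\]
where $\cO$ acts on $\C[X]$ through the torus. We give $e_{n_1}\ot\dots\ot e_{n_m}\ot\nu$ the bidegree
\begin{equation}\label{eq:bidegree}
 \Big(w\nu-\sum_l n_l\,s_{a_1}\cdots s_{a_{l-1}}\al_{a_l},\ \nu\Big),
\end{equation}
and we call the $n_l$ its occupation numbers. Then $\Pi_{\mathbf a}$ is a bigraded module. It is the tensor product of the $\Pi_{a_l}$ in which the right degree of each factor is matched with the left degree of the next one. We use Soibelman's theorem \cite[Chapter 3]{ks} in the following graded form.
\begin{enumerate}[(S1)]
\item The module $\Pi_{\mathbf a}$ has no non-trivial bigraded submodule. The modules of two reduced words of $w$ are isomorphic by a map that preserves all $\Omega_\nu$.
\item Let $l$ be the highest weight vector of the irreducible representation $V(\lambda)$. Then $u_{kl}$ acts on $\Pi_{\mathbf a}$ as zero unless $\mathrm{wt}\,k\geq w\lambda$. If $\mathrm{wt}\,k=w\lambda$, then $u_{kl}$ and $u_{kl}^*$ map $\Omega_\nu$ to nonzero multiples, independent of $\nu$, of $\Omega_{\nu+\lambda}$ and $\Omega_{\nu-\lambda}$.
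\end{enumerate}
We also allow countable products of such quantum groups. In that case $X$ is a direct sum, tensor products of the $\pi_a$ are restricted with respect to $e_0$, and (S1) and (S2) remain valid.

\subsection{Based algebras}
A \emph{based $\G$-algebra} over a set $\sB$ is a $*$-algebra $\cA=\bigoplus_{y,y'}1_y\cA1_{y'}$, with orthogonal projections $1_y$ indexed by $y\in\sB\times X$, together with a left $\cO$-module structure such that
\[
 u_{kl}\act(ab)=\sum_m(u_{km}\act a)(u_{ml}\act b),\qquad (u_{kl}\act a)^*=u_{lk}\act a^*,\qquad u_{kl}\act1_{(c,\mu)}=\delta_{kl}1_{(c,\mu+\mathrm{wt}\,k)} .
\]
We write $\cA(c,c')=\bigoplus_{\mu,\nu}1_{(c,\mu)}\cA1_{(c',\nu)}$, which is a bigraded $\cO$-module. We regard $\cA$ as a $*$-category with objects $(c,\mu)$. After adding direct sums, it is a module category over $\Rep(\G)$, with $V\ot(c,\mu)=\bigoplus_k(c,\mu+\mathrm{wt}\,k)$ and $1_V\ot a=(u_{kl}\act a)_{k,l}$. Conversely, unitary module functors $\Phi_c$ from the representation category of the torus to a module $C^*$-category define the based algebra $\bigoplus\Mor(\Phi_{c'}(\nu),\Phi_c(\mu))$.

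An \emph{invariant unitary} of degree $s\in X$ at $c$ is a family of unitaries $z\in1_{(c,\mu+s)}\cA1_{(c,\mu)}$, one for each $\mu$ and all denoted by the same letter, such that $u_{kl}\act z=\delta_{kl}z$. Multiplication by an invariant unitary commutes with the action of $\cO$.

\subsection{Finite buildings}
If $K$ is simply laced, let $G$ be the split simply connected group of the same type over $\F_r$. If $K$ has type $B_n$, $C_n$, $F_4$ or $G_2$, let $G$ be the simply connected twisted group ${}^2A_{2n-1}(r)$, ${}^2D_{n+1}(r)$, ${}^2E_6(r)$ or ${}^3D_4(r)$, respectively. We recall some facts from \cite{carter}.

The finite group $G$ has a Borel subgroup $B=TU$ and Weyl group $W$. There are embeddings $\SL_2(k_i)\to G$, and the images $\dot s_i$ of the standard Weyl elements satisfy the braid relations. Let $h_i(a)$ be the image of $\mathrm{diag}(a,a^{-1})$. Then $T=\prod_ih_i(k_i^\times)$. For adjacent $i$ and $j$, we have
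\begin{equation}\label{eq:torus}
 s_j(h_i(a))=h_i(a)h_j(a'),
\end{equation}
where $a'=a$ if $k_i\subset k_j$, and $a'$ is the norm of $a$ to $k_j$ otherwise.

Let $\sB=G/B$ be the set of chambers of the building of $G$. A panel of type $i$ has $r_i+1$ chambers. If one of them is opposite to a chamber $d$, then all but exactly one are. Consecutive chambers of a gallery are always distinct. Fix a reduced word $\mathbf i=(i_1,\dots,i_N)$ of $w_0$. Any $N$ consecutive letters of $\mathbf i\mathbf i^*=(i_1,\dots,i_N,i_1^*,\dots,i_N^*)$ form a reduced word of $w_0$.

\begin{lemma}\label{lem:generic}
\begin{enumerate}[(i)]
\item Any $4N+1$ chambers have a common opposite.
\item Two chambers that are opposite to both $c$ and $c'$ are joined by a gallery of length $2N$ consisting of such chambers.
\item Let $Y$ be a set of at most $4N+1$ chambers opposite to $c$, and let $d\in Y$. There is a gallery $c=c_0,\dots,c_{2N}=d$ of type $\mathbf i\mathbf i^*$ such that $c_k$ is opposite to $c_l$ whenever $l-k\geq N$, and $c_0,\dots,c_N$ are opposite to all chambers in $Y$.
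\end{enumerate}
\end{lemma}
\begin{proof}
The $D=\prod_lr_{i_l}$ chambers opposite to a given chamber are the endpoints of the galleries of type $\mathbf i$ starting there. Since $|\sB|\leq\prod_l(r_{i_l}+1)$, we have $D\geq(1-N/r)|\sB|$, which gives (i).

In one step of a random gallery, being opposite to a given chamber is lost with probability at most $1/r$. So in (ii), each of the two chambers is joined by an admissible gallery of length $N$ to at least $(1-3N/r)|\sB|>|\sB|/2$ chambers.

Likewise, at least $(1-N^2/r)D^2$ galleries of type $\mathbf i\mathbf i^*$ starting at $c$ satisfy the first condition of (iii). The stabilizer of $c$ is transitive on the chambers opposite to $c$, so at least $(1-N^2/r)D$ of these galleries end at $d$. They are determined by $c_N$, and the second condition excludes at most $N(4N+1)D/r$ values of $c_N$. We conclude because $5N^2+N<r$.
\end{proof}

\subsection{Finite general linear groups}\label{subsec:gl}
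Let $\Xi$ be the direct limit, along the norm maps, of the character groups of the groups $\F_{r^n}^\times$. We write it additively. A \emph{place} of $k_i$ is an orbit $v\subset\Xi$ of multiplication by $r_i$. Since $r_i^n$ has $r_i^n-1$ fixed points, the places of $k_i$ satisfy \eqref{eq:euler} with $r_i$ instead of $r$. Let $\Div_i$ be the free abelian group on the places, with $\deg v=|v|$, and let $\Div_i^0$ be the kernel of the degree. We write $v_0=\{0\}$.

By Green's theorem \cite{green}, the places label the cuspidal representations $\varrho_v$ of $\GL_{|v|}(k_i)$. The central character $\chi_v$ of $\varrho_v$ is the restriction to $k_i^\times$ of any element of $v$, viewed as a character of the multiplicative group of the extension of degree $|v|$. We define $\chi_x$ for $x\in\Div_i$ multiplicatively.

We view a unitary representation of $\GL_n(k_i)$ as a functor on the groupoid of $n$-dimensional vector spaces. Together, these representations form a tensor category under
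\[
 (\pi\times\pi')(E)=\bigoplus_{E'\subset E}\pi(E/E')\ot\pi'(E') .
\]
Summation over the complements of $E'$ defines a braiding \cite{js}. Its components $c_{v,v'}:\varrho_v\times\varrho_{v'}\to\varrho_{v'}\times\varrho_v$ satisfy $c_{v,v'}^*=c_{v',v}$.

Fix a non-trivial additive character $\psi$ of $\F_r$, and extend it to larger fields by the trace. The representations $\varrho_v$ and $\varrho_v\times\varrho_{v'}$ have one-dimensional spaces of Whittaker vectors, and $c_{v,v'}$ acts on the latter by the Shahidi gamma factor $\Gamma(v,v')$ \cite{sz}. If $v\neq v'$, then $\varrho_v\times\varrho_{v'}$ is irreducible, so $\Gamma(v,v')^{-1}c_{v,v'}$ is unitary. The operator $c_{v,v}$ has the eigenvalue $\Gamma(v,v)$ on the generic constituent and $-r_i^{|v|}\Gamma(v,v)$ on the other one. It generates the Hecke algebras of type $A$ with parameter $r_i^{|v|}$ \cite{hl,js}.

By the Hasse-Davenport relation, there is a function $\varphi:\Xi\to\mathbb R$ with $\varphi(r\xi)=\varphi(\xi)$ such that the Gauss sum $-\sum_{a\in\F_{r^n}^\times}\xi(a)\psi(a)$ has argument $n\varphi(\xi)$ whenever $r^n\xi=\xi$. Identifying divisors with functions on $\Xi$, put
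\[
 \gamma_i(x,y)=\exp\Big(\sqrt{-1}\,d_i\sum_{\xi,\xi'}x(\xi)y(\xi')\varphi(\xi-\xi')\Big),\qquad x,y\in\Div_i .
\]
Thus $\gamma_i(v,v')$ is the phase of the product of the Gauss sums attached to the orbits of $r_i$ on $v\times v'$. The following is our only deep arithmetic input.

\begin{theorem}[Soudry, Ye and Zelingher \cite{sz,yz,zelingher}]\label{thm:gamma}
For all places $v,v'$ of $k_i$, the number $\Gamma(v,v')$ is a positive multiple of $\gamma_i(v,v')$, up to signs of the form $(-1)^{|v||v'|}$, $\chi_v(-1)^{|v'|}$ and $\chi_{v'}(-1)^{|v|}$.
\end{theorem}
Other conventions replace $\varphi$ by $-\varphi$ for all $i$ at once, which has no effect on our arguments. The signs disappear in degree zero. Hence the bimultiplicative extension of $\Gamma/|\Gamma|$ equals $\gamma_i$ on $\Div_i^0\times\Div_i^0$, and there $\gamma_i(y,x)=\gamma_i(x,y)^{-1}$.

\section{The rank one case}\label{sec:rankone}
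Fix $i\in I$, and write $k=k_i$ and $t=r_i^{-1/2}$. Let $\UU=\prod_v\mathrm U_{t^{|v|}}(2)$, where $v$ runs over the places of $k$. Its weights are the pairs $\mu=(\mu_1,\mu_2)$ of divisors. Put $n(\mu)=\deg(\mu_1-\mu_2)$. Let $c_*\in\mathbb P^1(k)$ be the first coordinate line, and choose $l_c\in\SL_2(k)$ with $l_cc_*=c$ for every $c\in\mathbb P^1(k)$.

\begin{proposition}\label{prop:rankone}
There is a based $\UU$-algebra $\cB$ over $\mathbb P^1(k)$ with the following properties.
\begin{enumerate}[(i)]
\item There are unitaries $\sigma_{cc'}\in1_{(c,0)}\cB1_{(c',0)}$ with $\sigma_{cc'}\sigma_{c'c''}=\sigma_{cc''}$.
\item At every $c$, there are invariant unitaries $z_s$ of degree $s\in\Div_i^0\oplus\Div_i^0$. They form a projective representation whose cocycle is independent of $c$, and
\[
 z_{(x,-x)}\,z_s=\gamma_i(x,s_1-s_2)\,z_s\,z_{(x,-x)} .
\]
\item Let $c\neq c'$ and $\deg(\mu_1+\mu_2)=\deg(\nu_1+\nu_2)$. Then $\dim1_{(c,\mu)}\cB1_{(c',\nu)}$ is the coefficient of $z^{-(n(\mu)+n(\nu))/2}$ in the power series $(1-z)/(1-r_iz)$.
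\item If $n(\mu)=-n<0$, then $(c,\mu)$ is a finite orthogonal sum of objects $(c',\mu+l(v_0,-v_0))$ with $n/2\leq l\leq n$. The sum of $r_i^{-l}$ over the summands is $1$.
\item The module $\cB(c,c')$, with the left and right multiplications by the $z_s$, depends only on $l_c^{-1}l_{c'}$. Suppose that $l_c$ is multiplied on the right by an upper triangular matrix with diagonal $(a,a^{-1})$. Then $z_s$ at $c$ is multiplied by $\chi_{s_1-s_2}(a)^{\epsilon}$, for a universal sign $\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an action on filtrations.} Let $\cM$ be the semisimple $C^*$-category whose simple objects are the decreasing filtrations $F=(F_a)_{a\in\Z}$ of $k^2$ with $F_a=k^2$ for $a\ll0$ and $F_a=0$ for $a\gg0$. A filtration has jumps $m_1\geq m_2$, and if $m_1>m_2$, it also determines a line $c$.

For $F\subset F'$, the graded space $E=\bigoplus_aF'_a/F_a$ carries the operator $J$ of degree $-1$ induced by the inclusions $F'_a\subset F'_{a-1}$. The filtrations between $F$ and $F'$ correspond to the $J$-invariant graded subspaces of $E$. Let $U_E$ be the group of operators $1+y$ on $E$ with $y$ strictly raising degrees. It has the character $\psi_J(1+y)=\psi(\operatorname{tr}Jy)$. For a representation $\pi$ of $\GL_n(k)$, put
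\[
 \pi\ot F=\bigoplus_{F'\supset F,\ \dim E=n}\pi(E)^{U_E,\psi_J}\ot F',
\]
where the superscript denotes the isotypic subspace. These are degenerate Whittaker spaces of the kind studied by Zelevinsky \cite{zelevinsky}.

Every $U_E$-orbit of subspaces of $E$ contains exactly one graded subspace $E'$, and the stabilizer of $E'$ maps onto $U_{E'}\times U_{E/E'}$. The character $\psi_J$ is trivial on the kernel of this map if and only if $JE'\subset E'$. In that case, it descends to the product of the two characters $\psi_J$. Frobenius reciprocity therefore gives natural unitaries $(\pi\times\pi')\ot F\cong\pi\ot(\pi'\ot F)$. They are associative, since for three factors both composites are given by the same argument for two-step flags. The group $\SL_2(k)$ acts on $\cM$ by module autoequivalences.

\emph{Step 2: the cusp.} Suppose that $F$ has line $c_*$ and that $m_1-m_2$ is large compared with $n$. Then $F'$ is determined by its jumps, and $E=E_1\oplus E_2$, where $E_1$ and $E_2$ are cyclic for $J$ and the degrees in $E_1$ are far above those in $E_2$. So $\pi(E)^{U_E,\psi_J}$ is a Whittaker space of a Harish-Chandra restriction of $\pi$.

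In particular, $\varrho_v\ot F$ has two simple summands, in which one jump is raised by $|v|$. The standard basis of $k^2$ provides generators of $E_1$ and $E_2$, and hence unit vectors $b_1,b_2$ in the two multiplicity spaces, uniformly in $F$. An upper triangular matrix with diagonal $(a,a^{-1})$ acts on them by $\chi_v(a)$ and $\chi_v(a)^{-1}$.

The braiding $c_{v,v'}$ multiplies $b_1\ot b_1$ and $b_2\ot b_2$ by $\Gamma(v,v')$. The vector $b_2\ot b_1$ is supported on the $U_E$-invariant subspace $E_1$, whereas $b_1\ot b_2$ is spread evenly over its complements. Hence
\[
 c_{v,v'}(b_2\ot b_1)=r_i^{|v||v'|/2}\,b_1\ot b_2 .
\]
Write $\hat\Gamma=\Gamma/|\Gamma|$. For $v\neq v'$, it follows, using adjoints, that $\Gamma(v,v')^{-1}c_{v,v'}$ is the flip, multiplied by $\hat\Gamma(v,v')^{-1}$ on the two mixed tensors. For $v=v'$, the eigenvalues of $c_{v,v}$ show that the non-generic constituent corresponds to the line spanned by
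\[
 b_1\ot b_2-\hat\Gamma(v,v)\,t^{|v|}\,b_2\ot b_1 .
\]
These are the formulas for the restriction from $\UU$ to its torus, twisted by a $2$-cocycle whose commutator is
\begin{equation}\label{eq:commutator}
 (\mu,\nu)\mapsto\hat\Gamma(\mu_1,\nu_2)^{-1}\hat\Gamma(\mu_2,\nu_1)^{-1} .
\end{equation}
Let $\cT$ be the category of finite-dimensional $\Z^2$-graded Hilbert spaces, on which $\Rep(\UU)$ acts through this twisted restriction and the degree map.

\emph{Step 3: the action of $\Rep(\UU)$.} The unitaries $\Gamma(v,v')^{-1}c_{v,v'}$ make $\cM$ a module over the Deligne product of the Hecke categories generated by the $\varrho_v$. We identify the non-generic constituent of $\varrho_v\times\varrho_v$ with the exterior square.

For $v_0$, the exterior square is the trivial representation of $\GL_2(k)$. It acts as the shift of filtrations, since this is the only case with $\dim E=2$ and $J=0$. Modulo the shift, the graph of $\varrho_{v_0}$ is a star with one infinite ray for each $c\in\mathbb P^1(k)$. It follows that, for any bound, the filtrations with $m_1-m_2$ above that bound generate $K_0(\cM)$ as a module over $\varrho_{v_0}$ and the shifts.

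For every $v$, Step 2 shows that on such filtrations the third exterior power of $\varrho_v$ acts as zero and the second one acts as the shift by $|v|$. By commutativity, the same holds on all of $K_0(\cM)$. Quantum Schur-Weyl duality now shows that the action factors through the polynomial representations of $\UU$. The determinants act by equivalences, so the action extends to $\Rep(\UU)$.

\emph{Step 4: the functors $\Phi_c$.} First consider only the factor $\mathrm U_t(2)$ at $v_0$. As a module over this factor, $\cT$ is equivalent to the representation category of the torus. By the duality between module categories and actions \cite{dcy,neshveyev}, a unitary module functor on $\cT$ that sends a given simple object to $m$ is an equivariant $*$-homomorphism from the standard Podle\'s sphere to the algebra of $m$.

The Podle\'s sphere is generated by the entries of a $2\times2$ projection, subject to relations of degree at most two. So such a functor amounts to a projection in $\End(\C^2\ot m)$ satisfying equations in $\End(\C^2\ot\C^2\ot m)$. A module natural transformation amounts to a single morphism intertwining these projections. Consequently, module functors and transformations that are given for all large $m_1-m_2$ extend uniquely to $\cT$.

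Step 2 thus gives a functor $\Phi:\cT\to\cM$. For a representation $Y$ of the remaining factors of $\UU$, it also gives an isomorphism between $Y\ot\Phi(\cdot)$ and $\Phi(Y\ot\cdot)$ for large $m_1-m_2$. This isomorphism extends uniquely, and by uniqueness the extensions are natural and multiplicative in $Y$. So $\Phi$ is a module functor for $\Rep(\UU)$.

For a weight $\mu$ of $\UU$, put $\Phi_c(\mu)=l_c\Phi(\mu\ot0)$, where $0\in\Z^2$ is viewed as an object of $\cT$. Let $\cB$ be the based algebra of the $\Phi_c$. For $s$ of degree $(0,0)$, a unitary $0\to s\ot0$ in $\cT$ defines $z_s$. The commutator of these unitaries is \eqref{eq:commutator}, up to an inversion that we absorb in the sign of $\varphi$. Hence (ii) follows from Theorem \ref{thm:gamma}, and (v) follows from the action of triangular matrices in Step 2.

\emph{Step 5: dimensions.} Modulo the shift, the class $f_c(n)$ of $\Phi_c(\mu)$ depends only on $n=n(\mu)$. It satisfies $\varrho_{v_0}f_c(n)=f_c(n+1)+f_c(n-1)$. By downward induction, $f_c(n)$ is the $n$-th vertex of the ray $c$ for all $n\geq0$. In particular, $f_c(0)$ is the center, which gives (i). Continuing the induction, we find for $n>0$ that
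\[
 f_c(-n)=\sum_{c'\neq c}f_{c'}(n)+(r_i-1)\sum_{1\leq l\leq n/2}r_i^{l-1}\,\Sigma_{n-2l},
\]
where $\Sigma_m$ is the sum of the vertices at distance $m$ from the center. The function $t^{\,\mathrm{distance}}$ is an eigenvector of the star with eigenvalue $t+t^{-1}$, so it takes the value $t^n$ on $f_c(n)$ for all $n\in\Z$. This proves (iv).

Finally, let $c\neq c'$. By Frobenius reciprocity, the inner product $\kappa(m,n)$ of $f_c(m)$ and $f_{c'}(n)$ satisfies $\kappa(m+1,n)+\kappa(m-1,n)=\kappa(m,n+1)+\kappa(m,n-1)$. It vanishes for $m,n>0$, so it depends only on $m+n$. Taking $m=0$ gives (iii).
\end{proof}

\section{A common base for the rank one algebras}\label{sec:base}
Consider the pairs $(i,v)$, where $i\in I$ and $v$ is a place of $k_i$. Let $X$ be the free abelian group on symbols $\al_{i,v}$ and $\omega_{i,v}$. Define coroots $\al_{i,v}^\vee$, dual to the $\omega_{i,v}$, by
\[
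 \langle\al_{j,v'},\al_{i,v}^\vee\rangle=a_{ij}\,\frac{|v\cap v'|}{|v|} .
\]
This Cartan matrix is symmetrized by the numbers $d_i|v|$. It has one connected component for each orbit $u$ of $r$ on $\Xi$. Put $\ell=\max d_i$. If $\ell=1$ or $\ell\nmid|u|$, the component is the Dynkin diagram of $K$. Otherwise every long node splits into $\ell$ nodes, and the component is the simply laced unfolding of that diagram.

Let $\G$ be the $q$-deformation for this root datum and this symmetrization, and let $\cO$ be its coordinate algebra. Let $\cO_i$ be the coordinate algebra of the Levi subgroup with simple roots $\al_{i,v}$, where $v$ varies. The elements $s_i=\prod_vs_{i,v}$ define an action of $W$ on $X$. By the standard theory of folding, reduced words of $W$ expand to reduced words in every component, and $w_0$ is the longest element in every component. So we have modules $\Pi_{\mathbf j}$ for all reduced words $\mathbf j$ of $W$.

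Let $\Lambda\subset X$ be spanned by the elements $\al_{i,v_0}$ and $\omega_{i,v_0}$, which we denote by $\al_i$ and $\omega_i$. Then $\Lambda/\Lambda^W=P$. Define a projection $\lambda\mapsto\bar\lambda$ of $X$ onto $\Lambda$ by $\bar\al_{i,v}=|v|\al_i$ and $\bar\omega_{i,v}=|v|\omega_i$, and put
\[
 \langle\lambda\rangle_i=\sum_v\langle\lambda,\al_{i,v}^\vee\rangle\,v\in\Div_i .
\]
We have $\deg\langle\lambda\rangle_i=\langle\bar\lambda,\al_i^\vee\rangle$, so the projection is $W$-equivariant. For $x=\sum x_vv\in\Div_i$, we write $\al_{i,x}=\sum x_v\al_{i,v}$ and $\omega_{i,x}=\sum x_v\omega_{i,v}$. The kernel $S$ of the projection is spanned by the $\al_{i,x}$ and $\omega_{i,x}$ with $x\in\Div_i^0$.

\begin{lemma}\label{lem:arithmetic}
\begin{enumerate}[(i)]
\item There is an alternating bicharacter $\beta$ on $S$ with $\beta(\al_{i,x},s)=\gamma_i(x,\langle s\rangle_i)$ for all $i\in I$, $x\in\Div_i^0$ and $s\in S$.
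\item The homomorphism $\theta:T\to\widehat S$ given by $\theta(h_i(a))(s)=\chi_{\langle s\rangle_i}(a)^\epsilon$ is $W$-equivariant.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We let $\beta$ be trivial on the span of the $\omega_{i,x}$. It remains to check that the prescribed values are alternating on the span of the $\al_{i,x}$. As a function on $\Xi$, the divisor $\langle\al_{j,y}\rangle_i$ is $a_{ij}$ times the average of $y$ over the orbits of $r_i$. Since $x$ and $\varphi$ are invariant under $r_i$, we get
\[
 \gamma_i(x,\langle\al_{j,y}\rangle_i)=\exp\Big(\sqrt{-1}\,d_ia_{ij}\sum_{\xi,\xi'}x(\xi)y(\xi')\varphi(\xi-\xi')\Big).
\]
As $d_ia_{ij}=d_ja_{ji}$, the same expression equals $\gamma_j(\langle\al_{i,x}\rangle_j,y)=\gamma_j(y,\langle\al_{i,x}\rangle_j)^{-1}$. Also, $\beta(\al_{i,x},\al_{i,x})=\gamma_i(x,x)^2=1$.

(ii) By \eqref{eq:torus}, we must show for adjacent $i,j$ and a place $v'$ of $k_j$ that
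\[
 \chi_{v'}(a')=\prod_v\chi_v(a)^{-\langle\al_{j,v'},\al_{i,v}^\vee\rangle},\qquad a\in k_i^\times .
\]
This is clear if $k_i=k_j$. Otherwise it is one of the identities
\[
 \chi_u(\mathrm{Norm}\,a)=\prod_{v\subset u}\chi_v(a)\quad(a\in\F_{r^\ell}^\times),\qquad \chi_v(a)=\chi_u(a)^{\ell|v|/|u|}\quad(a\in\F_r^\times),
\]
for an orbit $u$ of $r$ and orbits $v\subset u$ of $r^\ell$. Let $\xi\in u$. If $\ell$ divides $|u|$, the $\chi_v$ are the restrictions of $\xi,r\xi,\dots,r^{\ell-1}\xi$ to $\F_{r^\ell}^\times$. If not, then $v=u$ and $\chi_v=\chi_u\circ\mathrm{Norm}$. Both identities follow in each case.
\end{proof}

Let $\cZ$ be the twisted group algebra of $S$ with commutator $\beta$, spanned by unitaries $z_s$. We extend $\theta$ to $B$, trivially on $U$, and we view $\theta(b)$ as an automorphism of $\cZ$. Let $\cD$ be the based $\G$-algebra over $\sB$ that is spanned, at every chamber, by a copy of the $z_s$ as invariant unitaries.

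\begin{proposition}\label{prop:panels}
For every $i\in I$, there is a based $\G$-algebra $\cA_i\supset\cD$ over $\sB$ on which $\cO$ acts through $\cO_i$, with the following properties.
\begin{enumerate}[(i)]
\item The space $1_{(c,\mu)}\cA_i1_{(c',\nu)}$ is zero unless $c$ and $c'$ lie in one $i$-panel and $\bar\mu-\bar\nu\in\Z\al_i$. In each $i$-panel there are unitaries $\sigma_{cc'}$ as in Proposition \ref{prop:rankone}(i).
\item If $\langle\bar\mu,\al_i^\vee\rangle=-n<0$, then $(c,\mu)$ is a finite orthogonal sum of objects $(c',\mu+l\al_i)$ with $n/2\leq l\leq n$, and the sum of $r_i^{-l}$ over the summands is $1$.
\item For distinct $c,c'$ in an $i$-panel, $\cA_i(c,c')=\bigoplus_{s\in S}\Pi_iz_s$ with $\Omega_0=\sigma_{cc'}$. There is an automorphism $\tau_{cc'}$ of $\cZ$ lifting $s_i$ such that $\Omega_{\nu+s}z_s=\tau_{cc'}(z_s)\Omega_\nu$.
\end{enumerate}
Moreover, the product of the $\tau_{cc'}$ along a minimal gallery depends only on its endpoints.
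\end{proposition}
\begin{proof}
Choose a representative $g_c\in G$ of every chamber. Given an $i$-panel, fix $g$ such that $gB$ belongs to it. Write $g_c=gl_cb_c$ with $l_c\in\SL_2(k_i)$ and $b_c\in B$ for the chambers $c$ of the panel. Let $\cB$ be the algebra of Proposition \ref{prop:rankone} for these $l_c$.

Define $p:X\to\Div_i\oplus\Div_i$ by $p(\al_{i,v})=(v,-v)$, and by $p(\lambda)=(\langle\lambda\rangle_i,0)$ for all other basis vectors $\lambda$. This map respects roots and coroots, so it defines a homomorphism from $\cO_i$ to the coordinate algebra of $\UU$. It maps $S$ into $\Div_i^0\oplus\Div_i^0$. For $\bar\mu-\bar\nu\in\Z\al_i$, put
\[
 1_{(c,\mu)}\cA_i1_{(c',\nu)}=1_{(c,p\mu)}\cB1_{(c',p\nu)} .
\]
This is a based algebra with invariant unitaries $z_{p(s)}$ of degree $s\in S$.

Let $S_i=\{\al_{i,x}\mid x\in\Div_i^0\}$. The class of $\mu-\nu$ modulo the $\al_{i,v}$ defines a grading of $\cA_i$ by the free abelian group $S/S_i$, and $\cO_i$ preserves this grading. By Proposition \ref{prop:rankone}(ii), the commutator of the $z_{p(s)}$ agrees with $\beta$ when one argument lies in $S_i$. After twisting the multiplication of $\cA_i$ by a $2$-cocycle on $S/S_i$, it therefore equals $\beta$. We can then rescale the $z_{p(s)}$ so that they multiply as in $\cZ$. We make these choices in the same way for all $i$-panels. Finally, at the chamber $c$ we compose the resulting embedding of $\cZ$ with $\theta(b_c)$. This defines $\cD\subset\cA_i$, and (i) and (ii) are clear.

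Let $c\neq c'$. By Proposition \ref{prop:rankone}(iii), the coefficient $u_{11}$ at every place annihilates $\sigma_{cc'}$. The relations of $\mathrm U_{t^{|v|}}(2)$ then give a module map $\Pi_i\to\cA_i(c,c')$ with $\Omega_0\mapsto\sigma_{cc'}$, which is injective by (S1). The simple bigraded modules $\Pi_iz_s$ have different supports, so their sum is direct. In a bidegree with $\bar\mu=s_i\bar\nu-l\al_i$, this sum has dimension equal to the number of effective divisors of degree $l$. By \eqref{eq:euler} and Proposition \ref{prop:rankone}(iii), it is all of $\cA_i(c,c')$.

In particular, $\Omega_{\nu+s}z_s$ and $z_{s_i(s)}\Omega_\nu$ span the same one-dimensional component. By (S2), their ratio is independent of $\nu$. This proves (iii).

Let $\tau_i$ be the automorphism obtained for $l_c=1$, $l_{c'}=\dot s_i$ and $b_c=b_{c'}=1$. By Lemma \ref{lem:arithmetic}(ii), we have $\tau_i\theta(h)\tau_i^{-1}=\theta(s_i(h))$. Together with Proposition \ref{prop:rankone}(v), this shows that $\tau_{cc'}=\tau_i\theta(h)$ if $g_c^{-1}g_{c'}\in U\dot s_ihU$ with $h\in T$. Hence the product along a minimal gallery of type $(j_1,\dots,j_m)$ from $c$ to $d$ is
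\[
 \tau_{j_1}\cdots\tau_{j_m}\theta(h),\qquad\text{where } g_c^{-1}g_d\in U\dot s_{j_1}\cdots\dot s_{j_m}hU .
\]
It remains to show that the $\tau_i$ satisfy the braid relations.

Suppose that $\langle s\rangle_i=0$. Then $\tau_{cc'}(z_s)=\zeta z_s$ with $\zeta$ independent of $c,c'$ when all $b_c$ are trivial. Here $\Omega_s$ is the image of $\sigma_{cc'}$ under a group-like element of $\cO_i$, which acts as an automorphism. So the relation $\sigma_{cc'}\sigma_{c'c''}=\sigma_{cc''}$ for three distinct chambers gives $\zeta^2=\zeta$. Thus $\tau_i$ fixes $z_s$ whenever $\langle s\rangle_i=0$.

The group $S$ is generated by $W$-invariant elements and the $\omega_{m,x}$ with $x\in\Div_m^0$. By symmetry, it suffices to check the braid relation for $i\neq j$ on $z_s$ with $s=\omega_{i,x}$. Write this relation as $ws_j=s_mw$, where $m\in\{i,j\}$ and $w$ is the alternating word ending in $i$, and let $\tau_w$ be the corresponding product. Since $s_j$ fixes $s$, the element $s_m$ fixes $w(s)$. Hence $\tau_w\tau_j(z_s)=\tau_w(z_s)=\tau_m\tau_w(z_s)$.
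\end{proof}

\section{A module category of finite covolume}\label{sec:lattice}
In this section, tensor products of bimodules are taken over $\cD$, and a \emph{map} is an $\cO$-linear $\cD$-bimodule map. For a minimal gallery $c=c_0,\dots,c_m=d$ of type $\mathbf j$, put
\[
 H(c,d)=\cA_{j_1}(c_0,c_1)\ot\dots\ot\cA_{j_m}(c_{m-1},c_m)=\bigoplus_{s\in S}\Pi_{\mathbf j}z_s,\qquad \Omega_{cd}=\sigma_{c_0c_1}\ot\dots\ot\sigma_{c_{m-1}c_m} .
\]
For $m=0$, we put $H(c,c)=\cD(c,c)$. The left action of $\cD$ on $H(c,d)$ is determined by the product of the $\tau$'s along the gallery. So by (S1) and Proposition \ref{prop:panels}, the modules of two minimal galleries from $c$ to $d$ are isomorphic by a unique map preserving $\Omega_{cd}$. We identify them in this way. By uniqueness, the identifications are compatible with concatenation of galleries.

Let $c$ and $c'$ lie in an $i$-panel, and suppose that both are opposite to $d$. Let $e$ be the chamber of the panel that is not opposite to $d$. Then $H(c,d)=\cA_i(c,e)\ot H(e,d)$, and multiplication in the first factor gives a map
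\[
 \cA_i(c',c)\ot H(c,d)\to H(c',d),\qquad a\ot h\mapsto a\cdot h .
\]
These left multiplications are associative, and $\sigma_{c'c}\cdot\Omega_{cd}=\Omega_{c'd}$. Right multiplications are defined in the same way. The next lemma is the key step.

\begin{lemma}\label{lem:slide}
Let $c_0,\dots,c_{N+1}$ be a gallery in which $(c_0,c_N)$, $(c_1,c_{N+1})$ and $(c_0,c_{N+1})$ are opposite pairs. Then
\[
 a\cdot(h\ot b)=(a\ot h)\cdot b
\]
for all $a\in H(c_0,c_1)$, $h\in H(c_1,c_N)$ and $b\in H(c_N,c_{N+1})$.
\end{lemma}
\begin{proof}
Let $i$ be the type of the first step, and put $j=i^*$, $w=s_iw_0$ and $d=c_{N+1}$. Let $e$ be the chamber in the $i$-panel of $c_0$ that is not opposite to $d$. The difference of the two sides is a map
\[
 f:M=H(c_0,c_1)\ot H(c_1,d)=\cA_i(c_0,c_1)\ot\cA_i(c_1,e)\ot H(e,d)\to H(c_0,d),
\]
and it vanishes on $\Omega=\sigma_{c_0c_1}\ot\Omega_{c_1d}$.

Call a bidegree $(\mu,\nu)$ extremal if $\bar\mu=w_0\bar\nu$, and let $M_0$ be the part of $M$ in extremal bidegrees. By (S1), every nonzero bigraded submodule of $H(c_0,d)$ has a nonzero extremal part. It therefore suffices to show that $f(M_0)=0$.

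The first two factors of $M$ change $\bar\nu$ only by multiples of $\al_i$. The roots that occur in \eqref{eq:bidegree} for the third factor project to positive multiples of positive roots other than $\al_i$. So in $M_0$, all occupation numbers of the third factor are zero. Thus $M_0=\bigoplus M_0(x,y)$, where the effective divisors $x,y\in\Div_i$ record the occupation numbers of the first two factors.

For dominant $\lambda\in X$, let $a_\lambda$ be the coefficient of $V(\lambda)$ of bidegree $(w_0\lambda,\lambda)$. Both $a_\lambda$ and $a_\lambda^*$ preserve $M_0\cap\ker f$. Under the Levi subgroup of type $i$, the lowest weight vector of $V(\lambda)$ generates an irreducible representation with highest weight $w\lambda$. Let $u\in\cO_i$ be its coefficient of bidegree $(w_0\lambda,w\lambda)$. By (S2), the element $a_\lambda$ acts on $M$ as $u$ on the first two factors, tensored with the coefficient of bidegree $(w\lambda,\lambda)$ on the third. The latter and its adjoint are bijective on the span of the vectors with zero occupation numbers.

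If $\lambda\in\Lambda$ and $\langle\lambda,\al_j^\vee\rangle=0$, then $u$ is group-like. The space $M_0(0,0)$ has one-dimensional components, and they occur exactly in the extremal bidegrees with $\langle\bar\nu,\al_j^\vee\rangle=0$. So $M_0(0,0)$ is generated by $\Omega$ under these $a_\lambda$, their adjoints and $\cD$. Hence $f$ vanishes on $M_0(0,0)$.

For each place $v$ of $k_i$, there is a weight $\lambda=\omega_{j,v'}$ for which $u$ is the coefficient $u_{21}$ at $v$, up to a scalar and a group-like element. From the coproduct $u_{21}\mapsto u_{22}\ot u_{21}+u_{21}\ot u_{11}$, we get
\[
 a_\lambda:M_0(x,y)\to M_0(x+v,y)\oplus M_0(x,y-v),\qquad a_\lambda^*:M_0(x,y)\to M_0(x,y+v)\oplus M_0(x-v,y).
\]
In both cases, the first component is bijective. By induction on $\deg(x+y)$, the map $f$ vanishes on every $M_0(x,y)$.
\end{proof}

\begin{lemma}\label{lem:commute}
Let $c,c'$ lie in an $i$-panel and $d\neq d'$ in a $j$-panel, and suppose that $c$ and $c'$ are opposite to $d$ and $d'$. Then $(a\cdot h)\cdot b=a\cdot(h\cdot b)$ for all $a\in\cA_i(c',c)$, $h\in H(c,d)$ and $b\in\cA_j(d,d')$.
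\end{lemma}
\begin{proof}
If $j\neq i^*$, the two panels contain a unique closest pair of chambers $e,e'$, at distance $N-2$. Then $H(c,d)=\cA_i(c,e)\ot H(e,e')\ot\cA_j(e',d)$, and similarly for the other three pairs. So $a$ and $b$ act on different factors.

If $j=i^*$, let $e$ be the chamber in the panel of $c$ that is not opposite to $d$. It is opposite to $d'$. We may assume that $h=a'\ot h'$ with $a'\in\cA_i(c,e)$ and $h'\in H(e,d)$. Two applications of Lemma \ref{lem:slide} give
\[
 (a\cdot h)\cdot b=(aa')\cdot(h'\ot b)=a\cdot(a'\cdot(h'\ot b))=a\cdot(h\cdot b).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:loops}
Consider a closed gallery based at $d$ that consists of chambers opposite to $c$. Successive right multiplication by the $\sigma$'s of this gallery is the identity on $H(c,d)1_{(d,0)}$. The same holds with left and right exchanged.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:generic}(ii), we may assume that the gallery has length at most $4N+1$. Apply Lemma \ref{lem:generic}(iii) to its set of chambers to get $c=c_0,\dots,c_{2N}=d$. For $a_l\in H(c_{l-1},c_l)$ and $0\leq m\leq N$, consider
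\[
 a_1\cdots a_m\cdot(a_{m+1}\ot\dots\ot a_{m+N})\cdot a_{m+N+1}\cdots a_{2N}\in H(c,d).
\]
By Lemma \ref{lem:commute}, the order in which the left and right multiplications are performed is irrelevant. By Lemma \ref{lem:slide}, the expression is then independent of $m$. Comparing $m=0$ with $m=N$ gives
\[
 (a_1\ot\dots\ot a_N)\cdot\sigma_{c_Nc_{N+1}}\cdots\sigma_{c_{2N-1}c_{2N}}=a_1\cdots a_N\cdot\Omega_{c_Nd} .
\]
The left hand sides span $H(c,d)1_{(d,0)}$, because the $\sigma$'s are invertible. The operator of our closed gallery fixes $\Omega_{c_Nd}$, and it commutes with the left multiplications by $a_1,\dots,a_N$ by Lemma \ref{lem:commute}. Hence it is the identity. The argument for the other side is the mirror image of this one.
\end{proof}

The free product of the $\cA_i$, amalgamated over $\cD$, is a based $\G$-algebra. Let $\cA$ be its quotient by the ideal generated by the elements
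\[
 x\act(\sigma_{c_0c_1}\cdots\sigma_{c_{m-1}c_m}-1_{(c_0,0)}),
\]
where $x\in\cO$ and $c_0,\dots,c_m=c_0$ is a closed gallery of length at most $2N+1$. This is an $\cO$-invariant $*$-ideal, so $\cA$ is a based $\G$-algebra. The building has diameter $N$, so in $\cA$ the product $\sigma_{cd}$ of the $\sigma$'s along a gallery from $c$ to $d$ is independent of the gallery. We identify all objects $(c,0)$ by these unitaries and call the result $o$.

\begin{proposition}\label{prop:nonzero}
All projections $1_{(c,\mu)}$ are nonzero in $\cA$. For $\nu\in\Lambda$, the dimension of $\Mor((d,\nu),o)$ is the coefficient of $e^\nu$ in
\[
 \prod_{\al>0}\frac{1-e^{-\al}}{1-q^{-(\al,\al)}e^{-\al}} .
\]
\end{proposition}
\begin{proof}
For a chamber $c$, Lemmas \ref{lem:generic}(ii) and \ref{lem:loops} identify the spaces $H(c,d)1_{(d,0)}$, with $d$ opposite to $c$, with a single space $\cH_c$. For $a\in\cA_i(c',c)$, define $a:\cH_c\to\cH_{c'}$ by left multiplication, using a chamber $d$ opposite to both $c$ and $c'$. This does not depend on $d$, by Lemmas \ref{lem:generic}(ii) and \ref{lem:commute}. Since any three chambers have a common opposite, it defines an action of $\cA_i$ on $\cH=\bigoplus_c\cH_c$. These actions agree on $\cD$, so the free product acts on $\cH$.

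Let $y=\sigma_{c_0c_1}\cdots\sigma_{c_{m-1}c_m}-1_{(c_0,0)}$ be as above, and choose $d$ opposite to all $c_l$. By Lemma \ref{lem:loops}, the element $y$ annihilates all of $H(c_0,d)$. Left multiplication is $\cO$-linear. So, with $\mathsf S$ the antipode,
\[
 (x\act y)\cdot h=\sum x_{(1)}\act\big(y\cdot(\mathsf S(x_{(2)})\act h)\big)=0,\qquad x\in\cO,\ h\in H(c_0,d).
\]
Thus $\cH$ is an $\cA$-module on which $1_{(c,0)}$ acts non-trivially. As $1_{(c,0)}\in\cO\act1_{(c,\mu)}$, the first assertion follows.

Multiplication along a minimal gallery gives a map $H(c,d)\to\cA(c,d)$. It sends $\Omega_{cd}$ to $\sigma_{cd}\neq0$, so it does not depend on the gallery. It is injective, because the summands $\Pi_{\mathbf j}z_s$ are simple, pairwise non-isomorphic and permuted transitively by the $z_s$. It turns the left and right multiplications into products in $\cA$.

For $c$ opposite to $d$, let $Y_d\subset\bigoplus_\nu\Mor((d,\nu),o)$ be the image of $1_{(c,0)}H(c,d)$. By Lemma \ref{lem:generic}(ii), it does not depend on $c$. Choosing $c$ opposite to both $d$ and $d'$, we see that $Y_d\,\cA_j(d,d')\subset Y_{d'}$. Since $Y_d$ contains the identity of $o$, it follows that $Y_d$ is all of $\bigoplus_\nu\Mor((d,\nu),o)$. The dimension formula now follows from \eqref{eq:bidegree} and \eqref{eq:euler}.
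\end{proof}

\begin{proof}[Proof of Theorem C]
The elements of $\Lambda^W$ define central group-like elements of $\cO$. They act on $\cA$ by automorphisms that permute the objects freely. We pass to the orbit category. This replaces $\Lambda$ by $P$ and the factor of $\G$ at $v_0$ by $K_q$. No morphism spaces are added up in this process, since morphisms change $\bar\mu$ by elements of $\sum_i\Z\al_i$, which meets $\Lambda^W$ trivially. Let $\cM$ be the resulting module category over $\Rep(K_q)$. By means of the $z_s$, each of its objects is a finite sum of objects $(c,\mu)$ with $\mu\in P$.

If $\mu$ is not dominant, Proposition \ref{prop:panels}(ii) decomposes $(c,\mu)$ into objects whose weights are higher and lie in the convex hull of $W\mu$. This process terminates. So every object is a finite orthogonal sum of objects $(c,\mu)$ with $\mu$ dominant.

Let $\mu$ and $\nu$ be dominant. The highest weight vector gives an isometry $\iota_c:(c,\mu)\to V(\mu)\ot o$. By Frobenius reciprocity,
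\[
 \Mor((d,\nu),V(\mu)\ot o)\cong\bigoplus_\lambda\Mor((d,\nu-\lambda),o),
\]
where $\lambda$ runs over the weights of $V(\mu)$ with multiplicity. By Proposition \ref{prop:nonzero}, this space is zero unless $\nu\leq\mu$, and it is spanned by $\iota_d$ if $\nu=\mu$.

Now let $f:(d,\nu)\to(c,\mu)$ be nonzero. Applying the above to $f$ and to $f^*$ gives $\nu=\mu$. Then $\iota_cf$ is a nonzero multiple of $\iota_d$, so $f^*f$ is a positive scalar, and so is $ff^*$. It follows that $\cM$ is a semisimple $C^*$-category. Its simple objects are the $(c,\mu)$ with $\mu$ dominant, and $\mu$ is an invariant of the isomorphism class. All of them are subobjects of objects $V\ot o$, so $\cM$ is connected.

Put $\Dim(c,\mu)=q^{2(\mu,\rho)}$ for dominant $\mu$, and extend additively. Since $q^{2(\al_i,\rho)}=r_i^{-1}$, Proposition \ref{prop:panels}(ii) shows that the same formula holds for all $\mu\in P$. Hence $\Dim(V\ot m)=\dim_q(V)\Dim(m)$. Moreover,
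\[
 \sum_{m\in\Irr(\cM)}\Dim(m)^2\leq|\sB|\sum_{\mu\text{ dominant}}q^{4(\mu,\rho)}<\infty .
\]
The formula for $\dim\Mor(o,V\ot o)$ follows from Proposition \ref{prop:nonzero}.
\end{proof}

\begin{remark}
For $G_2$ and its $7$-dimensional representation $V$, the formula gives $\dim\Mor(o,V\ot o)=r^5-r^3+r$. This is the degree of the smallest non-trivial unipotent representation of ${}^3D_4(r)$. The remaining summands of $V\ot o$ have $\Dim$ equal to $r^{-5}$, so there are $(r+1)(r^8+r^4+1)$ of them. This is the number of vertices of one type in the generalized hexagon of that group.
\end{remark}

\section{Bimodules over the hyperfinite factor}\label{sec:hyperfinite}
Since $r>2$, there is a nonzero $\xi\in\Xi$ with $r\xi=\xi$. The factor of $\G$ at $v=\{\xi\}$ is a second copy of the factor at $v_0$. Let $\Theta:\cM\to\cM$ be the action of the representation
\[
 1\oplus\bigoplus_i\big(V(\omega_{i,v})\oplus\overline{V(\omega_{i,v})}\big).
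\]
The functor $\Theta$ commutes with the action of $\Rep(K_q)$ and contains the identity functor as a summand. Because of the unitaries $z_s$, it acts on $K_0(\cM)$ in the same way as the corresponding self-conjugate representation $V_0$ of $K_q$. Put $\delta=\dim_q(V_0)$.

Let $\Tr$ be the trace on $\cM$ with $\Tr(1_m)=\Dim(m)$. The functors $\Theta$ and $V\ot(\cdot)$ multiply it by $\delta$ and $\dim_q(V)$, respectively. For a nonzero object $m$, let $R(m)$ be the hyperfinite tracial von Neumann algebra generated by the tower
\[
 \End(m)\xrightarrow{\Theta}\End(\Theta m)\xrightarrow{\Theta}\End(\Theta^2m)\xrightarrow{\Theta}\cdots
\]
with its normalized traces. We get trace preserving inclusions $1\ot R(m)\subset R(V\ot m)$. The next result is a version of Ocneanu's compactness argument for infinite graphs (compare \cite{schou}), in which the cusps of $\cM$ determine the flat part.

\begin{proposition}\label{prop:flat}
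We have $(1\ot R(m))'\cap R(V\ot m)=\End_{K_q}(V)\ot1$ for all $V\in\Rep(K_q)$ and all nonzero objects $m$.
\end{proposition}
\begin{proof}
The inclusion $\supset$ is clear. Let $\eta$ be in the relative commutant, and let $\eta_n$ be its conditional expectation onto $\End(V\ot\Theta^nm)$. Then $\eta_n$ commutes with $1\ot\End(\Theta^nm)$. So it is given by elements $f_n(y)\in\End(V\ot y)$ of norm at most $\|\eta\|$, one for each simple summand $y$ of $\Theta^nm$. We extend such families to direct sums by naturality. With normalized $2$-norms, we have
\begin{equation}\label{eq:martingale}
 \|\eta_{n+1}-\eta_n\|_2^2=\sum_{y\in\Irr(\cM)}p_n(y)\,\|f_{n+1}(\Theta y)-\Theta f_n(y)\|_2^2\to0,
\end{equation}
where $p_n(y)$ is the normalized trace of the $y$-isotypic projection of $\Theta^nm$.

The $p_n$ are the distributions of the Markov chain with transition probabilities
\[
 \frac{\dim\Mor(y',\Theta y)\,\Dim(y')}{\delta\,\Dim(y)} .
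\]
This chain is irreducible and aperiodic, and it is reversible with respect to $\Dim^2$. As $\cM$ has finite covolume, $p_n$ converges in total variation to a positive multiple of $\Dim^2$.

Choose a subsequence along which $f_n\to g$ and $f_{n+1}\to g'$ pointwise. By \eqref{eq:martingale}, we have $g'(\Theta y)=\Theta g(y)$ for all $y$. Restricting to the identity summand of $\Theta$ gives $g'=g$. So $g$ is a natural endomorphism of the functor $V\ot(\cdot)$ with $g(\Theta y)=\Theta g(y)$.

Fix a chamber $c$, and take $\mu$ so dominant that $\mu+\lambda$ is dominant for all weights $\lambda$ of $V$. For distinct $\lambda$, the objects $(c,\mu+\lambda)$ are simple and non-isomorphic. Hence $g(c,\mu)$ is a weight preserving operator $b_c$ on $V$. The identity $g(\Theta y)=\Theta g(y)$ and the invariance of the $z_s$ show that $g(c,\mu+\lambda)=b_c$ for all weights $\lambda$ of $V_0$. Repeating this, we get $g(c,\nu)=b_c$ for all $\nu\in P$.

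Let $c\neq c'$ lie in an $i$-panel, and let $u$ be the matrix of coefficients of $V$. Naturality of $g$ says that the entries of $b_cu-ub_{c'}$ annihilate $H(c,c')\subset\cA$. These entries are bihomogeneous. A bihomogeneous element of the coordinate algebra of a rank one Levi subgroup is a monomial times a polynomial in $u_{21}^*u_{21}$, so it is zero if it vanishes in the Soibelman representation. Therefore $b_cu=ub_{c'}$ on that Levi subgroup. Applying the counit gives $b_c=b_{c'}$.

So all $b_c$ are equal to one operator $b$, which commutes with every rank one Levi subgroup of $K_q$. Thus $b\in\End_{K_q}(V)$ and $g=b\ot1$. By dominated convergence, $\|\eta_n-b\ot1\|_2\to0$ along the subsequence, and hence $\eta=b\ot1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Taking $V$ trivial in Proposition \ref{prop:flat} shows that every $R(m)$ is a factor. It is of type II$_1$, since $\Dim$ is bounded on $\Irr(\cM)$ and $\delta>1$. In particular, $R(o)\cong R$.

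Let $\Mor_\infty(m,m')$ denote the off-diagonal corner of $R(m\oplus m')$. Let $F(V)$ be the $L^2$-completion of $\Mor_\infty(o,V\ot o)$. It is a bimodule over $R(o)$, with right action by composition and left action through $a\mapsto1\ot a$. Since all linking algebras are factors, the commutant of the right action is $R(V\ot o)$. For the same reason, the isometries
\[
 F(V)\ot_{R(o)}F(V')\to F(V'\ot V),\qquad \zeta\ot\zeta'\mapsto(1_{V'}\ot\zeta)\,\zeta'
\]
are surjective. They are natural and associative. So $F$ is a unitary tensor functor to the bimodules over $R(o)^{\mathrm{op}}\cong R$. Its values have conjugates and hence have finite index. By Proposition \ref{prop:flat}, applied to direct sums, $F$ is fully faithful.
\end{proof}

\begin{proof}[Proof of Corollary B]
After tensoring with $B(\ell^2)$, the functor of Theorem A defines an outer cocycle action of the dual of $K_q$ on the hyperfinite II$_\infty$ factor. The cocycle can be removed by stabilization \cite{vaesvainerman}. Outerness means that the dual action of $K_q$ on the crossed product is minimal. The dual of $K_q$ is amenable \cite[Section 2.7]{nt}, so the crossed product is injective (see e.g.~\cite{dero}).

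For the second assertion, let $V$ be the adjoint representation, and take the subfactor associated with the irreducible bimodule $F(V)$. Its category of bimodules is generated by $V\ot\overline V$, so it is $\Rep((K/Z(K))_q)$. The remaining statements are the theorems of \cite{adw} and \cite{arano}.
\end{proof}

\end{document}
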